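# The Dixmier Conjecture for Noncommutative Kleinian Singularities

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and statement of results

Dixmier [D1] asked whether every endomorphism of the Weyl algebra $A_1=A_1(\mathbb C)$ is an automorphism. Berest, Eshmatov and Eshmatov [BEE] extended the question to the domains $D_0=A_1,D_1,D_2,\dots$ Morita equivalent to $A_1$. They conjectured that every homomorphism $D_i\to D_j$ is an isomorphism.

The Weyl algebra is the first member of a larger family. Let $\Gamma\subset \mathrm{SL}_2(\mathbb C)$ be a finite group, $\mathbf e\in\mathbb C\Gamma$ its averaging idempotent, and $\tau\in\mathbb C\Gamma$ a central element. Crawley-Boevey and Holland [CBH] attach to these data the algebra
$$\mathcal O^\tau(\Gamma)=\mathbf e\,\big(\mathbb C\langle x,y\rangle\rtimes\Gamma\,/\,([x,y]-\tau)\big)\,\mathbf e .$$
We always assume that the coefficient of $1$ in $\tau$ is nonzero, so that $\mathcal O^\tau(\Gamma)$ is noncommutative. The family contains the fixed rings $A_1^\Gamma$ and the infinite-dimensional primitive quotients of $U(\mathfrak{sl}_2)$. For cyclic $\Gamma$, these algebras have the two features that make Dixmier's problem hard: their units are scalars, and they have automorphisms of arbitrarily large degree.

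We prove the conjecture of [BEE] for every member of this family with $\Gamma\ne\{1\}$. We do not settle the case $\Gamma=\{1\}$, for which we obtain only Corollary 3 and Theorem 4. Throughout, homomorphisms are unital, and homomorphisms and Morita equivalences are $\mathbb C$-linear.

### Main results

**Theorem 1.** *Let $\Gamma\neq\{1\}$, $\mathcal O=\mathcal O^\tau(\Gamma)$ and $\mathcal O'=\mathcal O^{\tau'}(\Gamma)$. For any nonzero right ideal $P\subseteq\mathcal O$, every injective homomorphism $\mathcal O'\to\mathrm{End}_{\mathcal O}(P)$ is an isomorphism. In particular, every injective endomorphism of $\mathcal O$ is an automorphism.*

The non-cyclic case is elementary. For $\Gamma$ cyclic of order $r$, the algebras $\mathcal O^\tau(\Gamma)$ are the generalized Weyl algebras $A(a)$ with $\deg a=r$ (Section 2.1), and we prove slightly more.

**Theorem 2.** *Let $\deg a\ge2$ and $1\le \deg a'\le\deg a$. For any nonzero right ideal $P\subseteq A(a)$, every injective homomorphism $A(a')\to\mathrm{End}_{A(a)}(P)$ is an isomorphism.*

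**Corollary 1.** *Let $\Gamma\ne\{1\}$, and let $D$ and $D'$ be domains Morita equivalent to $\mathcal O^\tau(\Gamma)$ and $\mathcal O^{\tau'}(\Gamma)$. Then every injective homomorphism $D'\to D$ is an isomorphism.*

Injectivity is automatic when $\mathcal O^{\tau'}(\Gamma)$ is simple, as $A_1^\Gamma$ is.

**Corollary 2.** *Every endomorphism of $U(\mathfrak{sl}_2)$ other than the augmentation is an automorphism. Thus every $\mathfrak{sl}_2$-triple in $U(\mathfrak{sl}_2)$ generates $U(\mathfrak{sl}_2)$.*

**Corollary 3.** *Let $\gamma\in\mathrm{Aut}\,D_i$ and $\gamma'\in\mathrm{Aut}\,D_j$ have the same finite order $r>1$. Then every homomorphism $\varphi:D_i\to D_j$ with $\varphi\gamma=\gamma'\varphi$ is an isomorphism.*

The main tool is a rationality theorem for the KP hierarchy.

**Theorem 3.** *Let $K$ be a number field, and let $L,H\in K(u)[\partial]$ satisfy $[L,H]=nL$. Assume that $L$ is monic of order $n\geq 1$ and that $H$ has order $k\ge2$. The leading coefficient $t_k$ of $H$ is then constant. Let $L(s),H(s)$ be the formal solution of*
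$$\partial_sL=[(L^{k/n})_+,L],\qquad \partial_sH=[(L^{k/n})_+,H]\tag{1}$$
*with initial value $(L,H)$. Then, for some $N\geq 1$, the coefficients of $L(s)$ and $H(s)$ lie in $K(u,v)$, where $v=(1+ks/t_k)^{1/N}$.*

Theorem 3 places a given homomorphism in an algebraic family. Reduction modulo primes turns this into a family of polynomial maps of the plane, which has a limit as $v\to\infty$. Along the family there is a polynomial vector field, and $\Gamma$-invariance forces it to vanish at the origin. Its eigenvalues there show that the order of the original homomorphism can be lowered. Only this last step uses $\Gamma\ne\{1\}$. For the Weyl algebra the argument gives the following.

**Theorem 4.** *Suppose that some homomorphism $D_i\to D_j$ is not an isomorphism. Then there are a nowhere vanishing polynomial vector field $E$ on $\mathbb C^2$, a nonconstant polynomial $R$ and an integer $\sigma\ge5$ such that $\operatorname{div}E=1$ and $E(R)=R/\sigma$.*

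We know of no earlier case of Theorem 1 with $\Gamma$ cyclic. Kitchin and Launois [KL] proved its analogue for quantum generalized Weyl algebras over a Laurent polynomial ring, which have nonscalar units. On the commutative side, Miyanishi [Mi] treats quasi-étale endomorphisms of $\mathbb C^2/\Gamma$ for $|\Gamma|$ even. Such maps preserve the smooth locus, which we cannot assume. The equivariant Jacobian theorem stated in [Mi] is the commutative counterpart of Corollary 3 for even $r$. For $\Gamma=\{1\}$, Kanel-Belov and Fedorov [KF] deduce the conjecture of [BEE] from the plane Jacobian conjecture, and Zheglov [Z] has announced a proof of Dixmier's original conjecture. We use none of these results.

Several of our methods are borrowed. Passing to the centre in characteristic $p$ is due to Tsuchimoto [T] and to Belov-Kanel and Kontsevich [BK]. The link between string equations and isomonodromy is due to Moore [Mo]. Deducing algebraicity from integrality and meromorphic continuation is the method of the Chudnovskys, André and Bost [CC, An, Bo].

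Section 2 collects preliminaries, and Section 3 proves Theorem 3. In Section 4 we construct the commutative family and its limit. The remaining results are proved in Section 5.

## 2. Preliminaries

### 2.1. Generalized Weyl algebras

For a polynomial $a$ of degree $r\ge1$, the algebra $A(a)$ is generated by $e,h,f$ with relations
$$[e,h]=e,\qquad[h,f]=f,\qquad fe=a(h),\qquad ef=a(h+1).$$
The following facts are standard [Ho, BJ, CBH].

- $A(a)$ is a Noetherian domain, with basis $h^ie^j$, $h^if^{j+1}$ $(i,j\ge0)$. It is contained in $\mathbb C[h][e^{\pm1}]$.
- For $q\in t\,\mathbb C[t]$, there is an automorphism $\Phi_q$ that fixes $e$ and sends $h$ to $h+q(e)$.
- The triples $(ce,h,c^{-1}f)$ and $(f,-h,e)$ satisfy relations of the same form, with a polynomial of the same degree.

Let $\mathcal D=\mathbb C(u)[\partial]$. The *symbol* of $c(u)\partial^n+(\text{lower order})$ is $c(u)z^n$. The group $\mu_r$ acts by $u\mapsto\omega u$, $\partial\mapsto\omega^{-1}\partial$, and "invariant" refers to this action. We embed $A(a)$ in $\mathcal D^{\mu_r}$ by
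$$f=u^r,\qquad h=u\partial/r,\qquad e=u^{-r}a(h).$$
Then $\operatorname{gr}A(a)=\mathbb C[u^r,uz,z^r]=\mathbb C[u,z]^{\mu_r}$. The ring $\mathcal D^{\mu_r}=\mathbb C(f)[h]$ is a principal ideal domain.

### 2.2. Endomorphism rings of ideals

For a nonzero right ideal $P$ of a Noetherian domain $\mathcal O$, we identify $\mathrm{End}_{\mathcal O}(P)$ with $\{X\in\operatorname{Frac}\mathcal O: XP\subseteq P\}$.

**Lemma 1.** *Suppose that $\mathcal O$ is filtered and $\operatorname{gr}\mathcal O$ is a normal, finitely generated commutative domain. Then the symbols of elements of $\mathrm{End}_{\mathcal O}(P)$ lie in $\operatorname{gr}\mathcal O$.*

*Proof.* Such a symbol preserves the nonzero ideal $\operatorname{gr}P$, so it is integral over $\operatorname{gr}\mathcal O$. ∎

Now let $\varphi:A(a')\to D=\mathrm{End}_{A(a)}(P)$ be injective. Put $r=\deg a$ and $r'=\deg a'$, and write $e',h',f'$ for the generators of $A(a')$.

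**Lemma 2.** *After applying an automorphism of $A(a)$ and replacing $P$ by an isomorphic fractional ideal, we may assume that $P,D\subset\mathcal D^{\mu_r}$ and that $\varphi(e')$ has positive order and constant leading coefficient.*

*Proof.* For $l\ge2$, the symbol of $\Phi_{t^l}(h^ie^j)$ is a constant times $z^{r(li+j)}$. For large $l$, these exponents are distinct on any given finite set of pairs $(i,j)\in\mathbb N\times\mathbb Z$. Applying this to a numerator and a denominator of $\varphi(e')$, we may assume that its symbol is $cz^n$ with $c\in\mathbb C^*$.

Write $P\mathcal D^{\mu_r}=X\mathcal D^{\mu_r}$ and replace $P$ by $X^{-1}P$. This conjugates $D$ into $\mathcal D^{\mu_r}$ and does not change symbols. Since $\varphi(e')$ is not a scalar, $n>0$. ∎

Rescale $e'$ and $f'$ so that $L=\varphi(e')$ is monic, of order $n$. Put $H=n\varphi(h')$ and $L^-=\varphi(f')$. Then
$$[L,H]=nL,\qquad L^-L=a'(H/n).\tag{2}$$
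Let $k=\operatorname{ord}H$ and $m=\operatorname{ord}L^-=r'k-n$. The first relation forces $k\ge1$. If $k\ge2$, it also forces the leading coefficient of $H$ to be constant. The same then holds for $L^-$, and $m>0$ because $L^-$ is not a scalar.

### 2.3. Isomonodromic extension

We need the following form of the Malgrange–Sibuya theorem [Sa, Ch. II, §6].

**Theorem 5.** *Let $\mathcal T$ be a simply connected complex manifold, $o\in\mathcal T$ and $t_0\in\mathbb C$. Let $q_1,\dots,q_n\in\zeta\,\mathscr O(\mathcal T)[\zeta]$, and assume that each $q_i-q_j$ with $i\neq j$ is nonzero and has a nowhere vanishing leading coefficient. Let $\mathcal M$ be the diagonal connection spanned by the functions $\zeta^{t_0}e^{q_i}$.*

*Suppose given a germ of meromorphic connection at $\zeta=\infty$ with a formal isomorphism to $\mathcal M|_o$. Then this pair extends to a flat meromorphic connection near $\{\infty\}\times\mathcal T$ with a formal isomorphism to $\mathcal M$. The extension is unique up to unique isomorphism.*

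### 2.4. An algebraicity criterion

The next lemma is a special case of the criteria in [CC, An, Bo]. We include a short proof.

**Lemma 3.** *Let $K\subset\mathbb C$ be a number field and $c=\sum c_IX^I\in K[[X_1,X_2]]$. Assume that:*

1. *at every place of $K$ there is $\rho\ge1$ with $|c_I|\le\rho^{|I|}$ for all $I\ne0$, and one can take $\rho=1$ at almost all places;*
2. *$c(e^{w_1}-1,e^{w_2}-1)$ extends to a meromorphic function on $\mathbb C^2$.*

*Then $c$ is algebraic over $K(X_1,X_2)$.*

*Proof.* We may assume $c_0=0$. If $c$ is transcendental, the series $X_1^iX_2^jc^l$ with $0\le i,j,l<b$ span a space $V$ of dimension $b^3$. Order the monomials in a way that refines degree, and let $J$ be the set of initial monomials of elements of $V$. Then $|J|=b^3$, so
$$S:=\sum_{I\in J}|I|\gg b^{9/2}.$$
Let $\Delta\ne0$ be the determinant of the $J$-coefficients of our $b^3$ series. By assumption 1, $|\Delta|\le\rho^S$ at the finite places. After enlarging $\rho$, we have $|\Delta|\le (b^3)!\,\rho^S$ at the infinite places.

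Write the function in assumption 2 as $\gamma_1/\gamma_2$, with $\gamma_i$ entire and $\gamma_2(0)=1$. The map $Y\mapsto\gamma_2^b\,Y(e^{w_1}-1,e^{w_2}-1)$ preserves initial terms. It therefore preserves $\Delta$, as one sees in a triangular basis of $V$. It also makes our series entire. So for every $\varrho>1$, Cauchy's estimate at the given embedding yields
$$|\Delta|\le(b^3)!\,C_\varrho^{\,b^4}\varrho^{-S}.$$
Fix $\varrho$ large and let $b\to\infty$. Since $b^4=o(S)$, this contradicts the product formula. ∎

## 3. Rationality of the top flow

In this section $L$ and $H$ are as in Theorem 3. We write $O(\partial^j)$ for a pseudodifferential operator of order at most $j$.

### 3.1. The formal flow

Let $\Lambda=L^{1/n}\in\mathcal E:=K(u)((\partial^{-1}))$. After a substitution $\partial\mapsto\partial+c(u)$, which does not affect Theorem 3, we have $\Lambda=\partial+O(\partial^{-1})$.

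The relation $[L,H]=nL$ gives $[\Lambda,H]=\Lambda$. A solution of $[\Lambda,X]=\Lambda$ has constant leading coefficient if its order is at least $2$. If its order is $1$, its leading coefficient is $u+\text{const}$. Subtracting powers of $\Lambda$, we find $t_i\in K$ with
$$H=\sum_{i=1}^kt_i\Lambda^i+M\Lambda,\qquad M=u+O(\partial^{-1}),\qquad[\Lambda,M]=1 .$$
Here $M$ is a form of the Orlov–Schulman operator [OS].

The first equation in (1) reads $\partial_sL=-[(\Lambda^k)_-,L]$. It has a unique formal solution, which is monic of order $n$. Put $B=(\Lambda(s)^k)_+$, and solve $\partial_sU=BU$, $U(0)=1$, in $K(u)[\partial][[s]]$. Then $g=\operatorname{Ad}U$ is an automorphism of $\mathcal E[[s]]$ that preserves differential operators, and $L(s)=g(L)$, $H(s)=g(H)$.

Let $M(s)$ solve $\partial_sM=-[(\Lambda^k)_-,M]$ with initial value $M$. Then $[\Lambda(s),M(s)]=1$, so $M(s)+ks\Lambda(s)^{k-1}$ solves $\partial_sX=[B,X]$. Hence
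$$g(\Lambda)=\Lambda(s)=\partial+O(\partial^{-1}),\qquad g(M)-ks\,g(\Lambda^{k-1})=M(s)=u+O(\partial^{-1}).\tag{3}$$
With $T=t_k+ks$, this gives
$$H(s)=T\Lambda(s)^k+\sum_{i<k}t_i\Lambda(s)^i+M(s)\Lambda(s).\tag{4}$$

### 3.2. Integrality

Solving (1) by recursion introduces the denominators $j!$. At almost all primes they cancel.

**Lemma 4.** *For almost all primes $\mathfrak p$ of $K$, the coefficients of $L(s)$ and $H(s)$ lie in $\mathfrak o[[s]]$, where $\mathfrak o\subset K(u)$ is the valuation ring of the $\mathfrak p$-adic Gauss norm.*

*Proof.* Call the elements of $\mathfrak o((\partial^{-1}))$ *integral*. For almost all $\mathfrak p$, the operators $L,H,\Lambda,M$ are integral. Write $g=\sum s^jg_j$. We show by induction on $j$ that $g_j$ preserves integral operators.

Let $j\ge1$. By induction, $g_j(XY)-g_j(X)Y-Xg_j(Y)$ is integral whenever $X$ and $Y$ are. Moreover, $g_j$ raises orders by a bounded amount. So if $\pi\in K$ is $\mathfrak p$-integral and $\pi g_j(u)$, $\pi g_j(\partial)$ are integral, then $\pi g_j$ preserves all integral operators. It is therefore enough to show that $g_j(u)$ and $g_j(\partial)$ are integral.

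Suppose not. Choose $\pi\in K$ of positive valuation such that $\pi g_j(u)$ and $\pi g_j(\partial)$ are integral and not both zero modulo $\mathfrak p$. Then $\pi g_j$ reduces to a continuous derivation $\delta$. The elements $\delta(u)$ and $\delta(\partial)$ are differential operators. Let $l\ge0$ be the larger of their orders.

By the Leibniz rule, $\delta$ maps $O(\partial^{-1})$ into $O(\partial^{l-1})$. On the other hand, (3) and the integrality of $g_{j-1}(\Lambda^{k-1})$ show that $\delta(\Lambda)$ and $\delta(M)$ are $O(\partial^{-1})$. Since $\Lambda-\partial$ and $M-u$ are $O(\partial^{-1})$, both $\delta(\partial)$ and $\delta(u)$ have order less than $l$. This is a contradiction. ∎

### 3.3. Meromorphic continuation

Choose an integer $u_0\ne-t_1$ at which the coefficients of $L$ and $H$ are regular. Fix any embedding $K\subset\mathbb C$. On $\mathcal T=\mathbb C^2$, with base point $o=0$, define functions $u$ and $s$ by
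$$u+t_1=(u_0+t_1)e^{w_1},\qquad T=t_k+ks=t_ke^{w_2}.$$

**Proposition 1.** *The coefficients of $L(s)$ and $H(s)$ converge near $o$ and extend to meromorphic functions on $\mathcal T$.*

This is an instance of the Painlevé property of isomonodromic deformations. We recover the operators from a Baker function, as in [SW].

*Proof.* *The initial connection.* Let $\Omega$ be a small disc around $u_0$, viewed as a subset of $\{s=0\}\subset\mathcal T$. There is $W=1+O(\partial^{-1})$, with coefficients holomorphic on $\Omega$, such that $\Lambda=W\partial W^{-1}$. The operator $W^{-1}MW-u$ commutes with $\partial$, so it has constant coefficients. Multiplying $W$ on the right by a series with constant coefficients, we arrange that $W^{-1}MW=u+t_0\partial^{-1}$ for some $t_0\in\mathbb C$. Put
$$q=(u+t_1)\zeta+\sum_{1<i<k}\frac{t_i}{i}\zeta^i+\frac Tk\zeta^k,\qquad\chi=\zeta^{t_0}e^q,\qquad x=\zeta^n.$$
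On $\Omega$, the formal function $\psi_0=W\chi$ satisfies $L\psi_0=x\psi_0$ and $H\psi_0=nx\partial_x\psi_0$.

Let $\mathcal F=\mathscr O_{\mathcal T}((\zeta^{-1}))\chi$. This is a formal connection of rank $n$ along $x=\infty$, and $\mathcal F_-=\zeta^{-1}\mathscr O_{\mathcal T}[[\zeta^{-1}]]\chi$ is a lattice in it. The module $\mathscr O_\Omega[\partial]\psi_0$ is free over $\mathscr O_\Omega[x]$ on $\psi_0,\dots,\partial^{n-1}\psi_0$, and it is stable under $\partial_u$ and $x\partial_x$. So it defines a flat connection $\mathcal V_\Omega$ on $\mathbb P^1\times\Omega$. This connection is logarithmic along $x=0$ and meromorphic along $x=\infty$, where its completion is $\mathcal F|_\Omega$.

*Extension to $\mathcal T$.* Pulled back to the $\zeta$-line, $\mathcal F$ becomes diagonal, with exponents $q(\omega\zeta)$, $\omega^n=1$. For $\omega\ne\omega'$, each coefficient of $q(\omega\zeta)-q(\omega'\zeta)$ vanishes either identically or nowhere, and the linear one vanishes nowhere. Theorem 5 therefore extends the germ at $(\infty,o)$ along $\{\infty\}\times\mathcal T$. By uniqueness, the extension is $\mu_n$-equivariant, descends to the $x$-line, and agrees with $\mathcal V_\Omega$ over $\Omega$.

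On $\mathbb C\times\mathcal T$, take the constant family whose fibre is $\mathcal V_\Omega|_o$. Since $\mathcal T$ is simply connected, the two flat bundles glue on a punctured neighbourhood of $\{\infty\}\times\mathcal T$. The result restricts to $\mathcal V_\Omega$, because $\partial_u$ trivializes $\mathcal V_\Omega|_{\mathbb C\times\Omega}$ along $\Omega$. The lattices $\mathcal F_-\subset\zeta\mathcal F_-$ now define vector bundles $\mathcal V\subset\mathcal V^+$ on $\mathbb P^1\times\mathcal T$.

*The Baker function.* Over $o$, the sections that are holomorphic on $\mathbb C$ and meromorphic at $\infty$ are spanned by $\partial^j\psi_0=(\zeta^j+\cdots)\chi$, $j\ge0$. They form a complement to $\mathcal F_-$. So $\mathcal V$ has no cohomology on $\mathbb P^1\times\{o\}$, and hence none on the fibres outside a proper analytic subset of $\mathcal T$.

By Grauert's theorem, the direct image of $\mathcal V^+$ on $\mathcal T$ is coherent. Outside that subset, the leading coefficient maps it isomorphically onto $\mathscr O_{\mathcal T}$. Hence there is a unique section $\psi=(1+O(\zeta^{-1}))\chi$, meromorphic on $\mathcal T$ and holomorphic near $o$. On $\Omega$ it equals $\psi_0$.

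A section that lies in $\mathcal F_-$ vanishes. Subtracting derivatives $\partial_u^j\psi$, we therefore get
$$x\psi=\tilde L\psi,\qquad nx\partial_x\psi=\tilde H\psi,\qquad\partial_s\psi=\tilde B\psi,$$
where $\tilde L,\tilde H,\tilde B$ are differential operators in $u$ with coefficients meromorphic on $\mathcal T$ and holomorphic near $o$. Write $\psi=\tilde W\chi$. Then $\tilde L=\tilde W\partial^n\tilde W^{-1}$ and $\tilde B=\tilde W\partial^k\tilde W^{-1}+\tilde W_s\tilde W^{-1}$, so $\tilde B=(\tilde L^{k/n})_+$.

Since $\partial_s$ commutes with $x$ and $x\partial_x$, the pair $(\tilde L,\tilde H)$ solves (1). It equals $(L,H)$ on $\Omega$, so its Taylor series is $(L(s),H(s))$. ∎

### 3.4. Proof of Theorem 3

Let $c$ be a coefficient of $L(s)$ or $H(s)$. Expand it in $X_1=(u-u_0)/(u_0+t_1)$ and $X_2=ks/t_k$. We check the hypotheses of Lemma 3. Proposition 1 gives the second one. Applied to each embedding of $K$, it also gives the first one at the infinite places.

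Let $Q\in\mathcal O_K[u]$ be a common denominator of the coefficients of $L$ and $H$, with $Q(u_0)\ne0$. The right-hand sides of (1) are differential polynomials over $\mathbb Z[1/n]$ in these coefficients. By induction,
$$\partial_s^jc\,|_{s=0}\in(nQ)^{-C(j+1)}\mathcal O_K[u]$$
for some constant $C$. This gives an exponential bound at every finite place. It also shows that the Taylor coefficients of $c$ in $s$ lie in $K[u,1/Q]$. So Lemma 4 gives $\rho=1$ at almost all places.

Thus $c$ is algebraic over $\mathbb C(u,s)$. As a function on $\mathcal T$, it then has only finitely many translates under $(2\pi i\mathbb Z)^2$. So for some $N$ it is a meromorphic function of $((u+t_1)^{1/N},v)\in(\mathbb C^*)^2$. Being algebraic, it is a rational function of these two variables. Finally, its expansion in $v-1$ has coefficients in $K(u)$, so $c\in K(u,v)$. ∎

## 4. The commutative family

We return to the setting of Section 2.2, with arbitrary $r,r'\ge1$, and assume $k\ge2$. We use the bracket $\{X,Y\}=X_zY_u-X_uY_z$. For a monic polynomial $\lambda$ of degree $n$ in $z$, we put $\ell=\lambda^{1/n}=z+O(1)$. Expansions are taken at $z=\infty$, and $(\cdot)_+$ denotes the polynomial part.

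### 4.1. Passing to the centre

**Proposition 2.** *There are $\lambda,F\in\mathbb C(u,v)[z]$, with $\lambda$ monic of degree $n$, such that:*

(i) *$\lambda$ divides $F^{r'}$;*

(ii) *$F=\sum_{i=1}^k\tau_i\ell^i+O(1)$, where $\tau_1-u,\tau_2,\dots,\tau_{k-1}\in\mathbb C$ and $\tau_k\in\mathbb C^*v^N$ for some $N\geq 1$;*

(iii) *$\lambda$ and $F$ have no pole along $v=1$, and their values there lie in $\mathbb C[u,z]^{\mu_r}$.*

*Proof.* Let $p_1,\dots,p_l$ be nonzero generators of $P$. We use only the relations (2), the invariance of $L$ and $H$, and identities expressing each $Lp_i$ and $Hp_i$ as an element of $\sum p_jA(a)$. These involve finitely many complex numbers. Specialize the $\mathbb Q$-algebra they generate to $\overline{\mathbb Q}$, keeping all leading coefficients and denominators nonzero. This does not change $n,k,r,r'$. So we may assume that everything is defined over a number field $K$ containing the roots of $a$ and $a'$.

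By Theorem 3, $L(s)$ and $H(s)$ lie in $K(u,v)[\partial]$. So does $g(L^-)=a'(H(s)/n)L(s)^{-1}$, which has no negative part. We drop the argument $s$ and reduce modulo a prime of $K$ with residue field $\mathbb F_p$, where $p$ is large. There are infinitely many such primes.

The division ring $\mathbb F_p(u,v)((\partial^{-1}))$ has prime degree $p$ over its centre $\mathbb F_p(u^p,v)((\partial^{-p}))$. Hence the centralizer of a noncentral element is commutative. Since $[\Lambda,M]=1$, the elements $\Lambda^p$ and $M^p$ commute with both $\Lambda$ and $M$, so they are central.

For $0<i<p$ we have $(\operatorname{ad}M\Lambda)^{p-1}\Lambda^i=\Lambda^i$. Also $(M\Lambda)^p-M\Lambda=M^p\Lambda^p$. Jacobson's formula applied to (4) now gives
$$H^p-H=t_kv^{Np}\Lambda^{pk}+\sum_{i<k}t_i\Lambda^{pi}+M^p\Lambda^p,\qquad M^p=u^p+O(\partial^{-p}).\tag{5}$$
Thus $L^p$ and $H^p-H$ are central. By (1) they are killed by $\partial_v$, so they lie in $\mathbb F_p(u^p,v^p)[\partial^p]$. Rename $(u^p,v^p,\partial^p)$ as $(u,v,z)$, and call these two elements $\lambda_p$ and $F_p$. Then (5) is (ii).

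The roots of $a'$ lie in $\mathbb F_p$, so
$$(L^-)^pL^p=\prod_{j\in\mathbb F_p}a'(H/n+j)=\text{const}\cdot(H^p-H)^{r'}.$$
This gives (i).

The same computation in $A(a)$ shows that $f^p$, $h^p-h$ and $e^p$ are nonzero multiples of $u^{rp}$, $u^p\partial^p$ and $\partial^{rp}$. The reduction of $A(a)$ is finite over the central ring $Z$ that they generate. The reductions of the $p_j$ therefore span over it a nonzero finite torsion-free $Z$-module. The values of $L^p$ and $H^p-H$ at $v=1$ preserve this module, so they are integral over $Z$. Hence they lie in $\mathbb F_p[u^p,\partial^p]$. They are invariant, which gives (iii).

The coefficients of $L^p$ and $H^p$ have numerators and denominators of degree $O(p)$. So those of $\lambda_p$ and $F_p$ have degrees bounded independently of $p$. Properties (i)–(iii) therefore pass to an ultraproduct of the fields $\mathbb F_p$, and this field embeds in $\mathbb C$. ∎

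The shift of $z$ that removes the coefficient of $z^{n-1}$ in $\lambda$ preserves (i)–(iii). From now on we assume that this coefficient is zero.

### 4.2. A bound on the roots

**Lemma 5.** *Let $\mathbb L\supset\mathbb C$ be a complete, algebraically closed, non-archimedean field whose absolute value is trivial on $\mathbb C$. Let $\lambda\in\mathbb L[z]$ be monic of degree $n$, with roots summing to zero. Let $F\in\mathbb L[z]$ vanish at the roots of $\lambda$, and assume that*
$$F=\sum_{i=1}^k\tau_i\ell^i+O(1),\qquad|\tau_1|=1,\qquad|\tau_i|\in\{0,1\}\ \ (i<k),\qquad|\tau_k|\ge1 .$$
*Then every root of $\lambda$ has absolute value at most $1$.*

*Proof.* A *cluster* is the smallest closed disc containing some set of at least two distinct roots of $\lambda$. There are finitely many clusters. For a cluster $C$, let $C^\circ$ be the largest open disc that contains $C$ and no further roots; for the largest cluster, $C^\circ=\mathbb L$. Let $\|\cdot\|_C$ be the Gauss norm of $C$.

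On the annulus $C^\circ\setminus C$ we have $\lambda=w^j$, where $j$ is the number of roots in $C$, counted with multiplicity, and $w$ is a coordinate. We expand analytic functions on the annulus as Laurent series in $w$. The form $F\,d\lambda/\lambda$ is polynomial, hence exact, so the series of $F$ has no constant term.

A *main term* is an analytic branch of some $\tau_i\lambda^{i/n}\neq0$ on the annulus. It is a monomial in $w$ of positive degree. Call it *regular* if $n\mid ij'$ whenever $j'$ is the number of roots in a residue class of $C$. A regular term extends analytically to the complement in $C^\circ$ of the smaller clusters. By our assumptions on the $\tau_i$, main terms of norm greater than $1$ with different indices have different norms.

Call $C$ *bad* if on $C^\circ\setminus C$ we can write $F=\Phi+G_++G_-$, where:

- $\Phi$ is a sum of main terms with distinct indices;
- $G_+$ contains only positive powers of $w$, and $G_-$ only negative ones;
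- the maximum $\nu$ of $\|G_-\|_C$ and the norms of the non-regular terms of $\Phi$ satisfies $\nu>\max(1,\|G_+\|_C)$.

Suppose the largest absolute value of a root is $\rho>1$. The roots sum to zero, so $|z|\le\rho$ is the largest cluster. It is bad: here $G_+=0$, and $\tau_1\ell$ is a non-regular term of norm $\rho$. We show that every bad cluster contains a smaller bad cluster, which is absurd.

Let $C$ be bad. Let $\Phi'$ be the sum of the regular terms of $\Phi$, and put $G=F-\Phi'$. Then $\|G\|_C=\nu$. Choose a coordinate $z$ in which $C$ is the unit disc, rescale $G$ and $\lambda$ to norm one, and reduce. We obtain a nonzero rational function $\bar G$, whose finite poles lie in residue classes that contain smaller clusters. At infinity,
$$\bar G=c\,\bar\lambda^{i/n}+O(z^{-1}),$$
where either $c=0$ or $\bar\lambda^{i/n}$ is not a polynomial.

Suppose that $\bar G$ is a polynomial. Then $c\ne0$. The form $G\,d\lambda/\lambda$ is exact, so its reduction has no residues. Hence $\bar G$ vanishes at the roots of $\bar\lambda$. It follows that $\bar G'-\frac in\bar G\bar\lambda'/\bar\lambda$ is a polynomial. It is also $O(z^{-2})$, so it is zero. Thus $\bar G=c\bar\lambda^{i/n}$, a contradiction.

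So $\bar G$ has a pole in some residue class, which is $C_1^\circ$ for a smaller cluster $C_1$. On $C_1^\circ\setminus C_1$, the function $\Phi'$ is again a sum of main terms. Hence $G=G'_++G'_-$ there, with no constant term. At the outer boundary of this annulus, $G'_+$ has norm at most $\nu$, and $G'_-$ has norm exactly $\nu$ because of the pole. Moving inwards, we get
$$\|G'_+\|_{C_1}\le\nu<\|G'_-\|_{C_1}.$$
Thus $C_1$ is bad. ∎

### 4.3. The limit

Put $\varepsilon=1/v$ and $d=\gcd(n,k)$. Consider the vector field
$$E=\frac{F}{n\lambda}\{\lambda,\cdot\}-\frac1k\{F,\cdot\}$$
on the $(u,z)$-plane.

**Proposition 3.** *The functions $\lambda$ and $F/\tau_k$ and the field $E$ are polynomial in $u,z,\varepsilon$ and are $\mu_r$-invariant. They satisfy*
$$\{\lambda,F\}=n\lambda,\qquad E(\lambda)=\tfrac nk\lambda,\qquad E(F)=F,\qquad\operatorname{div}E=1.\tag{6}$$
*At $\varepsilon=0$, there is an invariant polynomial $R\in\mathbb C[u,z]$, monic of degree $d$ in $z$, such that $\lambda=R^{n/d}$, $F/\tau_k=R^{k/d}$ and $E(R)=\frac dkR$.*

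*Proof.* By (i), $F$ is divisible by $z-z_i$ for each root $z_i(u,v)$ of $\lambda$. So the forms $F\,d\lambda/\lambda$ and $d\lambda\wedge dF/\lambda$ on $(u,v,z)$-space are polynomial in $z$. By (ii),
$$\frac{d\lambda\wedge dF}{n\lambda}=\frac{d\ell}{\ell}\wedge\Big((\ell+O(1))\,du+(\tau_k'\ell^k+O(1))\,dv\Big),$$
where $\tau_k'=d\tau_k/dv$. Taking polynomial parts gives $\{\lambda,F\}=n\lambda$, and the rest of (6) follows by direct computation. It also gives
$$\alpha:=\frac{\lambda_zF_v-\lambda_vF_z}{n\lambda}=\tau_k'\,(\ell^{k-1}\ell_z)_+ .$$
Put $\beta=(\lambda_vF_u-\lambda_uF_v)/(n\lambda)$, which is also polynomial in $z$. Then
$$\lambda_v=\alpha\lambda_u+\beta\lambda_z,\qquad F_v=\alpha F_u+\beta F_z.$$
Since $\deg_z\lambda_v<n-1$, the polynomial $-\beta$ is the quotient of $\alpha\lambda_u$ on division by $\lambda_z$. So these are $\mu_r$-equivariant evolution equations. Their right-hand sides are polynomial in $v$, in the coefficients of $\lambda$ and $F$, and in the $u$-derivatives of those coefficients. By (iii), all Taylor coefficients of $\lambda$ and $F$ at $v=1$ lie in $\mathbb C[u,z]^{\mu_r}$. In particular, $\lambda$, $F$ and $E$ are invariant.

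Apply Lemma 5 to the valuation of $\mathbb C(u,\varepsilon)$ along any irreducible curve in the $(u,\varepsilon)$-plane other than $\tau_1=0$. It shows that the coefficients of $\lambda$ lie in $\mathbb C[u,\varepsilon,\tau_1^{-1}]$. A pole along $\tau_1=0$ would appear in the Taylor coefficients at $v=1$. Hence $\lambda\in\mathbb C[u,z,\varepsilon]$.

Using (ii) once more, we get
$$\frac{F\lambda_z}{n\lambda}=\sum_{i\le k}\tau_i\,(\ell^{i-1}\ell_z)_+,\qquad E(u)=\sum_{i<k}\Big(1-\frac ik\Big)\tau_i\,(\ell^{i-1}\ell_z)_+ .$$
The leading coefficient of $\lambda_z$ is constant, so the first formula shows that $F/\tau_k\in\mathbb C[u,z,\varepsilon]$. In the second formula $\tau_k$ has cancelled, so $E(u)\in\mathbb C[u,z,\varepsilon]$. The same then holds for $E(z)=\big(\frac nk\lambda-E(u)\lambda_u\big)/\lambda_z$.

Finally, $E(u)/\tau_k$ vanishes at $\varepsilon=0$. This says that there the monic polynomials $\lambda^k$ and $(F/\tau_k)^n$ have the same logarithmic derivative in $z$. They are therefore equal, which gives $R$. It is a Laurent monomial in $\lambda$ and $F/\tau_k$, so it is invariant, and (6) gives $E(R)=\frac dkR$. ∎

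## 5. Proofs of the main results

### 5.1. Divisibility of orders

**Proposition 4.** *In the setting of Section 2.2, let $r\ge2$, $r'\le r$ and $k\ge2$. Then $n\mid k$ or $m\mid k$.*

*Proof.* Take the family of Proposition 3 and fix $\varepsilon\ne0$. Since $r\ge2$, invariance forces $dF$ and $E$ to vanish at the origin. By (6) we get $\lambda(0)=0$, and then $F(0)=0$ by (i).

Let $\lambda_{\min}$ be the lowest homogeneous part of $\lambda$, and let $F_2$ be the quadratic part of $F$. Then $\{\lambda_{\min},F_2\}=n\lambda_{\min}$, so $\{\cdot,F_2\}$ is not nilpotent. Hence $F_2=\xi\eta$ for independent linear forms $\xi,\eta$. Moreover, $\lambda_{\min}$ is a multiple of a monomial $\xi^i\eta^j$ with $i\neq j$, say $i>j$.

If $r\ge3$, then $\xi,\eta$ are $u,z$ up to order and scalars. So for every $r\ge2$, the invariant monomials in $\xi,\eta$ are those with $i\equiv j\pmod r$. Since $\lambda\mid F^{r'}$, we have $i\le r'\le r$. Therefore $r'=r$ and $(i,j)=(r,0)$.

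By (6), the linear part of $E$ multiplies $\xi^r$, $\eta^r$ and $\xi\eta$ by $n/k$, $m/k$ and $1$ respectively. These three monomials generate the invariants. So the eigenvalues of the linear part on the invariant forms of each degree are independent of $\varepsilon\ne0$. By continuity they are the same at $\varepsilon=0$.

At $\varepsilon=0$, the lowest homogeneous part of $R$ has positive degree and is an invariant eigenvector with eigenvalue $d/k$. Thus $d$ is a nonempty sum of terms, each equal to $n$, $m$ or $k$. All three are positive multiples of $d$, so the sum has only one term. If $d=n$ or $d=m$, we are done.

Otherwise $d=k$, and the lowest part of $R$ is quadratic. Moreover $n,m\ge2k$, so $r\ge4$. By invariance, at $\varepsilon=0$ we have
$$R=c\,uz+\cdots,\qquad E(u)=c'u+\cdots,$$
where $c\ne0$ and $c'\in\{n/(rk),\,m/(rk)\}$. Let $\gamma_t$ be the circle $u=t$, $|z|=t$. For small $t>0$, the polynomial $R$ has no zero on $\gamma_t$, and
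$$I=\frac1{2\pi i}\oint_{\gamma_t}\frac{E(u)|_{\varepsilon=0}}{R}\,dz$$
is close to $c'/c$. So $I\ne0$. On the other hand, $F/\tau_k\to R$ as $\varepsilon\to0$, so
$$I=\lim_{\varepsilon\to0}\ \tau_k\cdot\frac1{2\pi i}\oint_{\gamma_t}\Big(\frac{d\lambda}{n\lambda}-\frac{dF}{kF}\Big).$$
The second factor lies in $\frac1{nk}\mathbb Z$, while $\tau_k\to\infty$. As the limit is finite, it must be zero. This is a contradiction. ∎

### 5.2. Proof of Theorem 2

Apply Lemma 2. Consider all generating triples $(e',h',f')$ of $A(a')$ that satisfy the standard relations for some polynomial of degree $r'$ and have $\varphi(e')$ monic of positive order. Choose one with $k$ minimal.

Suppose $k\ge2$. If $n\mid k$, an automorphism $h'\mapsto h'-c\,e'^{\,k/n}$ lowers $k$. If $m\mid k$, we pass to the triple $(f',-h',e')$, rescale, and do the same. By Proposition 4 one of these cases occurs, which contradicts minimality. Hence $k=1$.

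By Lemma 1, all symbols of elements of $D$ lie in $\mathbb C[u,z]^{\mu_r}$. So (2) shows that $H$ has symbol $uz$, and that the symbol of $L^-$ is a multiple of $u^{r'}z^{r'-n}$. Thus $0<n\le r'\le r$ and $r\mid n$, which gives $n=r'=r$. The symbols of $L$, $H$ and $L^-$ now generate $\mathbb C[u,z]^{\mu_r}$. By induction on the order, $\varphi$ is surjective. ∎

### 5.3. Proof of Theorem 1

By Theorem 2, we may assume that $\Gamma$ is not cyclic. In the standard filtration, $\operatorname{gr}\mathcal O=\operatorname{gr}\mathcal O'=\mathbb C[x,y]^\Gamma$. Commutators lower degree by $2$ and induce a nonzero multiple of the Jacobian bracket [CBH, EG]. The following argument adapts the technique of leading forms from [D1, J].

Let $\varphi:\mathcal O'\to D=\mathrm{End}_{\mathcal O}(P)$ be injective. By Lemma 1, $\operatorname{gr}D\subseteq\mathbb C[x,y]^\Gamma$. Lift homogeneous generators of $\operatorname{gr}\mathcal O'$ to elements $X_i$, and put $c=\max_i\,(\deg\varphi(X_i)/\deg X_i)$. Then $\deg\varphi(Y)\le c\deg Y$ for all $Y$. If $c\le1$, then $\varphi$ is surjective, by comparing the dimensions of the filtered pieces.

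Suppose $c>1$. Let $X$ be a generator at which the maximum is attained, and let $R$ be the symbol of $\varphi(X)$. For $Y\in\mathcal O'$ and large $j$,
$$\deg\varphi\big((\operatorname{ad}X)^jY\big)\le c\deg Y+j(\deg R-2c)<\deg\varphi(Y)+j(\deg R-2).$$
So $\{R,\cdot\}$ acts nilpotently on the symbol of $\varphi(Y)$.

A form $G$ with $\{R,G\}=0$ satisfies $G^{\deg R}\in\mathbb C\,R^{\deg G}$. Such forms span at most a line in each degree, whereas $\mathcal O'$ has quadratic growth. So some symbol does not commute with $R$. By nilpotence, there is an invariant form $G$ with $G_1:=\{R,G\}\ne0$ and $\{R,G_1\}=0$.

The function $F=RG/G_1$ is invariant and homogeneous of degree $2$. It satisfies $\{R,F\}=R$, and its poles lie on $R=0$. Suppose it has a pole along a line, which we take to be $x=0$. Up to scalars, the terms of $R$ and $F$ of lowest order in $x$ are $x^iy^l$ and $x^{-j}y^{j+2}$, with $i,j\geq 1$. Their bracket has the nonzero coefficient $i(j+2)+jl$ and order $i-j-1<i$ in $x$. This contradicts $\{R,F\}=R$.

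So $F$ is a nonzero invariant quadratic form. But a finite subgroup of $\mathrm{SL}_2(\mathbb C)$ that fixes such a form is cyclic. ∎

### 5.4. Corollaries

*Proof of Corollary 1.* Let $\varphi:D'\to D$ be injective. Choose a progenerator $V$ of right $D'$-modules with $\mathrm{End}(V)=\mathcal O'$. It has rank one, and so does the progenerator $V\otimes_{D'}D$ over $D$. Under a Morita equivalence, the latter corresponds to a right ideal $P$ of $\mathcal O$. The equivalence of bimodule categories $V\otimes_{D'}(-)\otimes_{D'}V^*$ takes $\varphi$ to an injective algebra homomorphism
$$\mathcal O'\to\mathrm{End}_D(V\otimes_{D'}D)\cong\mathrm{End}_{\mathcal O}(P).$$
By Theorem 1 this is an isomorphism, and hence so is $\varphi$. ∎

*Proof of Corollary 2.* Let $U=U(\mathfrak{sl}_2)$, with Casimir element $C$, and let $B_c=U/(C-c)$. Each $B_c$ is a generalized Weyl algebra of degree $2$. We use three classical facts, the last of which is from [D2]:

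- every nonzero prime ideal of $U$ contains some $C-c$;
- the proper quotients of $B_c$ are finite-dimensional;
- the $B_c$ are pairwise non-isomorphic.

Let $\varphi$ be an endomorphism with $\varphi(\mathfrak{sl}_2)\ne0$. Since $\mathfrak{sl}_2$ is perfect and $\bigcap_j(C-c)^jU=0$, the image of $\varphi(\mathfrak{sl}_2)$ in $B_c$ is nonzero for every $c$. So the image of $\varphi(U)$ in $B_c$ is a noncommutative domain. By Gelfand–Kirillov dimension, it is a proper quotient of $U$. Hence $\varphi$ induces an injection $B_{c'}\to B_c$ for some $c'$. By Theorem 2 this is an isomorphism, so $c'=c$.

It follows that $\varphi(C)=C$ and that $\varphi$ is injective. By the snake lemma, every $C-c$ acts bijectively on $\operatorname{coker}\varphi$. So this cokernel is a vector space over the field $\mathbb C(C)$. It has countable dimension over $\mathbb C$, so it is zero. ∎

*Proof of Corollary 3.* Write $D_i=\mathrm{End}_{A_1}(P)$. By [BEE, §2.4], $\gamma$ is conjugation by a bijection $\theta$ of $P$ that is semilinear over an automorphism $\gamma_0$ of $A_1$ of order $r$. The units of $D_i$ are scalars, so we may assume $\theta^r=1$.

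Then $P$ is a finitely generated projective module over the simple ring $A_1\rtimes\langle\gamma_0\rangle$, with endomorphism ring $D_i^\gamma$. By [Al], $\langle\gamma_0\rangle$ is conjugate to $\mu_r$. So $D_i^\gamma$ is a simple domain Morita equivalent to $A_1^{\mu_r}$, and the same holds for $D_j^{\gamma'}$. By Corollary 1, $\varphi(D_i^\gamma)=D_j^{\gamma'}$.

For $\omega^r=1$, let $D_{i,\omega}$ and $D_{j,\omega}$ be the eigenspaces of $\gamma$ and $\gamma'$. They are nonzero, since the groups act faithfully on domains. By simplicity, $D_{i,\omega^{-1}}D_{i,\omega}=D_i^\gamma$. Therefore
$$D_{j,\omega}=D_{j,\omega}\,\varphi(D_{i,\omega^{-1}})\,\varphi(D_{i,\omega})\subseteq D_j^{\gamma'}\varphi(D_i)=\varphi(D_i).\qquad∎$$

### 5.5. The Weyl algebra

*Proof of Theorem 4.* As in the proof of Corollary 1, we obtain a non-surjective homomorphism $A_1\to\mathrm{End}_{A_1}(P)$. This is the setting of Section 2.2 with $r=r'=1$, so $k=n+m$. Choose generators with $k$ minimal, as in Section 5.2.

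If $k=1$, the symbols of $L$ and $L^-$ generate $\mathbb C[u,z]$, and the homomorphism is surjective. So $k\ge2$, and by minimality $n\nmid k$ and $m\nmid k$. Thus $n/d$ and $m/d$ are coprime and at least $2$, and $\sigma=k/d\ge5$.

Let $E_0$ be the field of Proposition 3 at $\varepsilon=0$, and let $R$ be as there. It remains to show that $E_0$ has no zeros. At a zero of $E_0$, the lowest homogeneous part of $R$ is an eigenvector of the linear part of $E_0$. So $d/k$ is a nonnegative integer combination of the two eigenvalues of that linear part.

At a smooth point of a curve of zeros, these eigenvalues are $0$ and $1$, because $\operatorname{div}E_0=1$. This is impossible, as $0<d/k<1$.

An isolated zero of $E_0$ is a limit of zeros of $E$ with $\varepsilon\ne0$. At such a zero, the eigenfunctions $\lambda$ and $F/\lambda$ vanish. They are local coordinates, because $\{\lambda,F/\lambda\}=n$. So the eigenvalues are $n/k$ and $m/k$, both there and in the limit. This is impossible too, as $d<\min(n,m)$. ∎

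We do not know whether a vector field with the properties in Theorem 4 exists.

## References

[Al] J. Alev, *Action de groupes sur $A_1(\mathbb C)$*, Lecture Notes in Math. 1197, Springer, 1986.

[An] Y. André, *G-functions and Geometry*, Vieweg, 1989.

[BJ] V. Bavula and D. Jordan, *Isomorphism problems and groups of automorphisms for generalized Weyl algebras*, Trans. Amer. Math. Soc. 353 (2001).

[BK] A. Belov-Kanel and M. Kontsevich, *The Jacobian conjecture is stably equivalent to the Dixmier conjecture*, Mosc. Math. J. 7 (2007).

[BEE] Yu. Berest, A. Eshmatov and F. Eshmatov, *Dixmier groups and Borel subgroups*, arXiv:1401.7356.

[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[CC] D. V. Chudnovsky and G. V. Chudnovsky, *Applications of Padé approximations to the Grothendieck conjecture on linear differential equations*, Lecture Notes in Math. 1135, Springer, 1985.

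[CBH] W. Crawley-Boevey and M. Holland, *Noncommutative deformations of Kleinian singularities*, Duke Math. J. 92 (1998).

[D1] J. Dixmier, *Sur les algèbres de Weyl*, Bull. Soc. Math. France 96 (1968).

[D2] J. Dixmier, *Quotients simples de l'algèbre enveloppante de $\mathfrak{sl}_2$*, J. Algebra 24 (1973).

[EG] P. Etingof and V. Ginzburg, *Symplectic reflection algebras, Calogero–Moser space, and deformed Harish-Chandra homomorphism*, Invent. Math. 147 (2002).

[Ho] T. Hodges, *Noncommutative deformations of type-A Kleinian singularities*, J. Algebra 161 (1993).

[J] A. Joseph, *The Weyl algebra — semisimple and nilpotent elements*, Amer. J. Math. 97 (1975).

[KF] A. Kanel-Belov and T. Fedorov, *The generalized Dixmier conjecture and the two-dimensional Jacobian conjecture*, arXiv:2610.33919.

[KL] A. Kitchin and S. Launois, *Endomorphisms of quantum generalized Weyl algebras*, arXiv:1311.3907.

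[Mi] M. Miyanishi, *Equivariant Jacobian conjecture in dimension two*, arXiv:2110.06709.

[Mo] G. Moore, *Geometry of the string equations*, Comm. Math. Phys. 133 (1990).

[OS] A. Orlov and E. Schulman, *Additional symmetries for integrable equations and conformal algebra representation*, Lett. Math. Phys. 12 (1986).

[Sa] C. Sabbah, *Isomonodromic Deformations and Frobenius Manifolds*, Universitext, Springer, 2007.

[SW] G. Segal and G. Wilson, *Loop groups and equations of KdV type*, Publ. Math. IHÉS 61 (1985).

[T] Y. Tsuchimoto, *Endomorphisms of Weyl algebra and $p$-curvatures*, Osaka J. Math. 42 (2005).

[Z] A. Zheglov, *The conjecture of Dixmier for the first Weyl algebra is true*, arXiv:2410.06959.
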